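\documentclass[journal,onecolumn,letterpaper]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,bm}

\newtheorem{theorem}{\indent Theorem}
\newtheorem{lemma}[theorem]{\indent Lemma}
\newtheorem{corollary}[theorem]{\indent Corollary}
\theoremstyle{remark}
\newtheorem{remark}{\indent Remark}
\theoremstyle{definition}
\newtheorem{example}{\indent Example}

\newcommand{\code}{\mathcal{C}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Ent}{\mathsf{H}_q}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\wt}{\mathsf{w}}
\newcommand{\Prob}{\mathsf{Prob}}
\newcommand{\Exp}{\mathsf{E}}
\newcommand{\Noise}{\mathsf{N}}
\newcommand{\be}{\bm{e}}
\newcommand{\bv}{\bm{v}}
\newcommand{\bx}{\bm{x}}
\newcommand{\by}{\bm{y}}
\newcommand{\bz}{\bm{z}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{List Sizes Near the Sphere-Packing Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
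Two improvements of the sphere-packing bound for list decoding are proved.
They apply to all codes, linear or not, over every fixed alphabet and at every
positive relative radius for which the capacity is positive. First, rates
within~$\eps$ of the list decoding capacity are shown to require list size
$\Omega(\log^2(1/\eps))$; the previous bound, $\Omega(\log(1/\eps))$, goes back
to Blinovskii (1986). Second, under strong (average-radius) list decodability,
the notion that underlies higher-order MDS codes, the optimal list size is shown
to be $\Theta(1/\eps)$. This closes the gap between random coding and the
$\Omega(1/\sqrt{\eps})$ bound of Guruswami and Narayanan. The leading constant
is also determined in the limit of large alphabets.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Throughout, $F$ is an alphabet of size $q \ge 2$, identified with the integers
modulo~$q$, and $\theta = 1 - 1/q$. A code is any nonempty subset
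$\code \subseteq F^n$, and its rate is $(\log_q |\code|)/n$. For a positive
integer~$L$ and a real $\tau \ge 0$, the code is called
\emph{$(\tau,L)$-list decodable} if every Hamming ball of radius~$\tau$ holds at
most~$L$ codewords. Given $\rho \in (0,\theta)$, we write $R_q(\rho,L)$ for the
upper limit, as $n \to \infty$, of the largest rate of a
$(\rho n,L)$-list decodable code in $F^n$.

Random coding and sphere packing yield the following classical estimates
(see~\cite{Elias}, \cite{ZP}), in which
\[
\Ent(x) = x \log_q (q-1) - x \log_q x - (1-x) \log_q (1-x) .
\]

\begin{theorem}[List decoding capacity]
\label{thm:capacity}
For every $\rho \in (0,\theta)$ and $L \ge 1$,
\[
1 - \Ent(\rho) - \frac{\Ent(\rho)}{L} \;\le\; R_q(\rho,L) \;\le\; 1 - \Ent(\rho) .
\]
\end{theorem}

Thus, a list size of $O(1/\eps)$ suffices for coming within~$\eps$ of the
capacity $1 - \Ent(\rho)$. The upper bound, however, does not depend on~$L$, and
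it is a long-standing question how large the list \emph{must} be. Over large
alphabets an answer is given by the next result of Shangguan and Tamo~\cite{ST}.

\begin{theorem}[Generalized Singleton bound]
\label{thm:Singleton}
For every $\rho \in (0,\theta)$ and $L \ge 1$,
\[
R_q(\rho,L) \le \max \Bigl\{ 0, \; 1 - \rho - \frac{\rho}{L} \Bigr\} .
\]
\end{theorem}

For a wide range of linear $[n,k]$ codes, Roth~\cite{Roth} (see also~\cite{GST})
sharpened the finite-length form of this bound to
\begin{equation}
\label{eq:Roth}
\tau \le \frac{L(n-k)}{L+1} ,
\end{equation}
and he introduced $L$-MDS codes, which meet~(\ref{eq:Roth}) in a strong sense.
Such codes exist for every~$L$~\cite{BGM}. Yet already for $L = 2$, and at a
fixed rate, they need fields that are exponentially large in~$n$~\cite{BDG}, and
even approaching~(\ref{eq:Roth}) forces the alphabet to grow~\cite{AGL}.
When~$q$ is fixed, Theorem~\ref{thm:Singleton} adds nothing to
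Theorem~\ref{thm:capacity} once $L \ge \rho/(\Ent(\rho) - \rho)$.

This work deals with fixed alphabets and large~$L$. Here, Blinovskii's
bound~\cite{Bl86} implies that a gap of~$\eps$ to capacity requires
\begin{equation}
\label{eq:Blinovskii}
L = \Omega \bigl( \log (1/\eps) \bigr) ;
\end{equation}
see~\cite{Bl05} and~\cite{RYZ} for nonbinary alphabets and~\cite{GN} for a short
proof. Later work improved the bound for particular list sizes and
rates~\cite{ABL00}, \cite{Polyanskiy}, treated radii close to~$\theta$~\cite{GV},
and proved that $L = \Omega(1/\eps)$ for \emph{random} codes and random linear
codes~\cite{GLM}, \cite{GN}. For general codes we are not aware of any earlier
improvement on the order of growth in~(\ref{eq:Blinovskii}).

Our results are stated in Sections~\ref{sec:intro-ordinary}
and~\ref{sec:intro-strong}.

\subsection{An improved bound for ordinary list decoding}
\label{sec:intro-ordinary}

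The first result, proved in Section~\ref{sec:ordinary}, shows
that~(\ref{eq:Blinovskii}) is not tight.

\begin{theorem}
\label{thm:ordinary}
For every $q \ge 2$ and $\rho \in (0,\theta)$ there is a constant
$\kappa = \kappa(q,\rho)$ such that, for all $L \ge 1$,
\[
R_q(\rho,L) \le 1 - \Ent(\rho) - 2^{-\kappa \sqrt{L}} .
\]
In particular, the rate $1 - \Ent(\rho) - \eps$ is attainable only if
$L = \Omega \bigl( \log^2 (1/\eps) \bigr)$.
\end{theorem}

\begin{remark}
\label{rem:idea}
The proof combines two devices of Guruswami and Narayanan~\cite{GN}. One is that
about $\log(1/\eps)$ codewords in a ball can be made to share many error
positions. The other is that the center of a ball can be moved toward a codeword
at a second-order cost in the density of the remaining codewords. We use them
together: the center is moved toward a whole group of $\Theta(\log(1/\eps))$
codewords, while a slightly smaller ball around the new center still holds
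almost its average share of the code. This allows us to repeat the move
$\Theta(\log(1/\eps))$ times, with geometrically decreasing step sizes.\qed
\end{remark}

\begin{remark}
\label{rem:open}
Theorem~\ref{thm:ordinary} does not settle the question for ordinary list
decoding. The optimal list size lies between $\Omega(\log^2(1/\eps))$ and
$O(1/\eps)$, and we do not know whether it is polynomial in $1/\eps$.\qed
\end{remark}

\subsection{A tight bound for strong list decoding}
\label{sec:intro-strong}

For the notion by which $L$-MDS codes are defined, we determine the order of the
optimal list size. Following~\cite{Roth}, a code is called
\emph{strongly-$(\tau,L)$-list decodable} if, for every $\by \in F^n$, the
Hamming distances from~$\by$ to any $L+1$ distinct codewords sum to more than
$(L+1)\tau$. (In~\cite{GN} this is called average-radius list decodability.)
Let $R^*_q(\rho,L)$ be the corresponding counterpart of $R_q(\rho,L)$; clearly
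$R^*_q(\rho,L) \le R_q(\rho,L)$.

Random coding applies to this notion too: for all~$n$ and~$L$ there is a
strongly-$(\rho n,L)$-list decodable code $\code \subseteq F^n$ with
\begin{equation}
\label{eq:random}
|\code| \ge \tfrac{1}{2} \cdot q^{\,n \left( 1 - \Ent(\rho) - \Ent(\rho)/L \right)}
\end{equation}
(the standard argument is recalled in the Appendix). In the other direction, the
main result of~\cite{GN} is that binary codes within~$\eps$ of capacity need
$L = \Omega(1/\sqrt{\eps})$. The next theorem, proved in
Section~\ref{sec:strong}, closes this quadratic gap over every alphabet.

\begin{theorem}
\label{thm:strong}
For every $q \ge 2$ and $\rho \in (0,\theta)$ there are constants
$c = c(q,\rho) > 0$ and $n_0 = n_0(q,\rho)$ such that, for all $n \ge n_0$ and
$L \ge 1$, every strongly-$(\rho n,L)$-list decodable code
$\code \subseteq F^n$ satisfies
\[
|\code| \le L \, n^3 \cdot q^{\,n \left( 1 - \Ent(\rho) - c/L \right)} .
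\]
\end{theorem}

Together with~(\ref{eq:random}), this gives the following corollary.

\begin{corollary}
\label{cor:strong}
For every $\eps > 0$, the smallest~$L$ such that
$R^*_q(\rho,L) \ge 1 - \Ent(\rho) - \eps$ satisfies
\[
\frac{c(q,\rho)}{\eps} \le L \le \left\lceil \frac{\Ent(\rho)}{\eps} \right\rceil .
\]
\end{corollary}

\begin{remark}
\label{rem:finite}
Since $n_0$ is independent of~$L$, the list size may grow with the length. For
every $L = o(n/\log n)$, the smallest redundancy $n - \log_q |\code|$ of a
strongly-$(\rho n,L)$-list decodable code is $n \Ent(\rho) + \Theta(n/L)$.\qed
\end{remark}

In Section~\ref{sec:large} we prove an explicit bound, which can be read as a
fixed-alphabet version of~(\ref{eq:Roth}). For $\delta \in (0,\theta)$, let
\[
\sigma_q(\delta) = \theta \cdot \frac{\theta \, \Ent(\delta) - \delta}{\theta - \delta} .
\]

\begin{theorem}
\label{thm:explicit}
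Let $\rho, \delta \in (0,\theta)$ and $L \ge 1$. Then
$R^*_q(\rho,L) > 1 - \Ent(\delta)$ only if
\begin{equation}
\label{eq:explicit}
\rho \le \frac{L \delta + \sigma_q(\delta)}{L+1} .
\end{equation}
\end{theorem}

As $q \to \infty$ we have $\Ent(\delta) \to \delta$ and
$\sigma_q(\delta) \to 0$, so~(\ref{eq:explicit}) turns into the asymptotic form
of~(\ref{eq:Roth}).

\begin{example}
\label{ex:bytes}
For $q = 256$ and $\delta = 0.4$ we have $1 - \Ent(\delta) = 0.4789\ldots$ and
$\sigma_q(\delta) < 0.2$. At any larger rate, strong list decodability thus
requires $\rho \le 0.4 - 0.2/(L+1)$. In comparison, sphere packing gives
$\rho \le 0.4$, and Theorem~\ref{thm:Singleton} gives
$\rho \le 0.522 \, L/(L+1)$.\qed
\end{example}

Theorem~\ref{thm:explicit} identifies the coefficient of $1/L$ for large~$q$,
with no restriction on how large~$L$ is relative to~$q$.

\begin{corollary}
\label{cor:large}
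Fix $\rho \in (0,1)$. For all sufficiently large~$q$ and all integers
$L \ge 2\rho/(1-\rho)$,
\[
R^*_q(\rho,L) = 1 - \Ent(\rho) - \frac{\rho + O(1/\log q)}{L} ,
\]
where the hidden constant depends only on~$\rho$.
\end{corollary}

\subsection{Notation}
\label{sec:notation}

We write $[n] = \{1,2,\ldots,n\}$ and use $\wt(\cdot)$ and $\dist(\cdot,\cdot)$
for Hamming weight and distance. The size of a sphere of radius~$w$ in $F^n$ is
$S_w = \binom{n}{w} (q-1)^w$, and it satisfies the standard estimate
\begin{equation}
\label{eq:sphere}
\frac{q^{\,n \Ent(w/n)}}{n+1} \le S_w \le q^{\,n \Ent(w/n)} .
\end{equation}

Let $\Noise_p$ be the distribution on~$F$ that gives mass $1-p$ to~$0$ and mass
$p/(q-1)$ to every other symbol. Under the product distribution
$\Noise_{w/n}^{\,n}$, each word of weight~$w$ has probability
$q^{-n \Ent(w/n)}$. The sum, or difference, of independent samples from
$\Noise_p$ and $\Noise_{p'}$ has distribution $\Noise_{p * p'}$, where
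\[
p * p' = p + p' - \frac{p p'}{\theta} .
\]
On $[0,\theta)$, this operation is strictly increasing in each argument, with
slope at most~$1$.

We will use two known facts about sums of independent bits.

\begin{lemma}[\cite{Darroch}, \cite{Hoeffding}]
\label{lem:bits}
Let~$W$ be a sum of~$n$ independent, not necessarily identically distributed,
$\{0,1\}$-valued random variables.
\begin{itemize}
\item[(a)]
$\Prob \{ W > \Exp W + u \} \le e^{-2u^2/n}$ for every $u \ge 0$.
\item[(b)]
If $\Exp W$ is an integer, then it is a most likely value of~$W$; hence
$\Prob \{ W = \Exp W \} \ge 1/(n+1)$.
\end{itemize}
\end{lemma}

\section{Proof of the bound for ordinary list decoding}
\label{sec:ordinary}

In this section~$q$ and~$\rho$ are fixed, and
\[
a = \frac{\rho}{q-1} , \qquad b = 1 - \rho , \qquad
\Delta = b - a , \qquad \Lambda = \ln \frac{b}{a} .
\]
Since $\rho < \theta$, both~$\Delta$ and~$\Lambda$ are positive. Note that
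$1 - \Delta > \rho$, and that~$\Lambda$ is the derivative at~$\rho$ of the
function $h(x) = \Ent(x) \ln q$.

For a nonempty set $Y \subseteq F^n$, let $P_{Y,i}(z)$ be the fraction of words
in~$Y$ whose $i$th entry equals~$z$. We call~$Y$ \emph{regular} if, for every
$J \subseteq [n]$ and $\bv \in F^n$, the inequality
\[
\Bigl| \, \bigl| \{ i \in J : x_i = v_i \} \bigr|
- \sum_{i \in J} P_{Y,i}(v_i) \Bigr| \le n^{7/8}
\]
fails for at most a fraction $2 n^{-1/4}$ of the words $\bx \in Y$. The next
lemma is proved in the Appendix, by an energy-increment argument of the kind
used in regularity lemmas.

\begin{lemma}
\label{lem:regular}
Every nonempty $X \subseteq F^n$ has a regular subset of size at least
$e^{-\sqrt{n}} |X|$.
\end{lemma}

The following lemma describes one move of the center. A move of length~$t$
brings~$g$ selected words closer by the full amount~$t$, and it brings many
other words closer by~$\Delta t$.

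\begin{lemma}
\label{lem:move}
Fix reals $\xi \in (0,a/6]$ and $\mu \in (0,\xi^3]$, and a positive integer~$g$
such that $(a/2)^g \ge \xi$. Let~$n$ be sufficiently large and write
$t = \lfloor \mu n \rfloor$. Suppose that $\by \in F^n$, and that
$X \subseteq F^n$ consists of at least $e^{2\sqrt{n}}$ words, all at distance at
least $\rho n$ from~$\by$. Then there exist a word~$\by'$ with
$\dist(\by,\by') = t$, distinct words $\bx_1, \ldots, \bx_g \in X$, and a subset
$X' \subseteq X$ such that:
\begin{itemize}
\item[(M1)]
$\dist(\bx_j,\by') = \dist(\bx_j,\by) - t$ for every $j \in [g]$;
\item[(M2)]
$\dist(\bx,\by') \le \dist(\bx,\by) - \Delta t$ for every $\bx \in X'$;
\item[(M3)]
$\ln |X'| \ge \ln |X| - (\Delta \Lambda + 6\xi/a) \, \mu n - o(n)$, where the
$o(n)$ term does not depend on~$X$ or~$\by$.
\end{itemize}
\end{lemma}

\begin{proof}
Let~$Y$ be the regular subset of~$X$ given by Lemma~\ref{lem:regular}, so that
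$|Y| \ge e^{\sqrt{n}}$, and write $P_i = P_{Y,i}$.

\emph{Step 1: selecting the $g$ words.}
By the assumption on distances, $\sum_{i \in [n]} P_i(y_i) \le b n$. Hence, the
set
\[
U_0 = \{ i \in [n] : P_i(y_i) \le b + \xi \}
\]
has size at least $\xi n/(b+\xi) \ge \xi n$. For each $i \in [n]$, let $z_i$ be
a symbol that maximizes $P_i$ over $F \setminus \{ y_i \}$. Then
$P_i(z_i) \ge (\rho - \xi)/(q-1) \ge a - \xi$ for every $i \in U_0$.

For $j = 1, 2, \ldots, g$, we select $\bx_j \in Y$ and let $U_j$ be the set of
coordinates in $U_{j-1}$ on which $\bx_j$ agrees with $\bz = (z_i)_{i \in [n]}$.
Suppose inductively that $|U_{j-1}| \ge (a/2)^{j-1} \xi n \ge \xi^2 n$. By
regularity, at least half of the choices of $\bx_j$ yield
\[
|U_j| \ge (a - \xi) |U_{j-1}| - n^{7/8} \ge (a/2) |U_{j-1}| ,
\]
and we take one such choice that differs from $\bx_1, \ldots, \bx_{j-1}$. At the
end we have a set $U = U_g \subseteq U_0$ on which all the selected words agree
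with~$\bz$, and
\begin{equation}
\label{eq:U}
|U| \ge \xi^2 n , \qquad t \le \xi |U| .
\end{equation}

\emph{Step 2: moving the center.}
Draw coordinates $i_1, \ldots, i_t$ from~$U$ uniformly without replacement, and
let~$\by'$ be obtained from~$\by$ by changing $y_i$ into $z_i$ at these
coordinates. Every outcome satisfies $\dist(\by,\by') = t$ and~(M1).

Apply regularity with $J = U$, once to $\bv = \bz$ and once to $\bv = \by$. It
follows that at least half of the words $\bx \in Y$ satisfy
\begin{equation}
\label{eq:typical}
\bigl| \{ i \in U : x_i = z_i \} \bigr| \ge (a - 2\xi) |U|
\quad \textrm{and} \quad
\bigl| \{ i \in U : x_i \ne y_i \} \bigr| \ge (\rho - 2\xi) |U| .
\end{equation}
Fix such a word~$\bx$. For $k \in [t]$, let $G_k$ equal~$1$ if~$\bx$ agrees
with~$\bz$ at $i_k$, let it equal $-1$ if~$\bx$ agrees with~$\by$ at $i_k$, and
let it equal~$0$ otherwise. Then
\[
\dist(\bx,\by') = \dist(\bx,\by) - \sum_{k \in [t]} G_k .
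\]
By~(\ref{eq:U}) and~(\ref{eq:typical}), conditioned on any values of the earlier
draws, we have $G_k = 1$ with probability at least $a - 3\xi$, and $G_k \ge 0$
with probability at least $\rho - 3\xi$. Therefore $\sum_k G_k$ stochastically
dominates a sum of~$t$ independent variables that take the values $(1,0,-1)$
with probabilities
\[
(a - 3\xi, \;\; \rho - a, \;\; b + 3\xi) .
\]
The latter sum is at least $\Delta t$ when exactly $\lceil b t \rceil$ of its
terms equal~$1$ and exactly $\lfloor a t \rfloor$ equal~$-1$. (When $q = 2$ we
have $\rho = a$, and no term equals~$0$.) By Stirling's formula, this event has
probability $e^{-It - o(n)}$, where~$I$ is the Kullback--Leibler divergence of
$(b, \rho-a, a)$ from the displayed distribution:
\[
I = b \ln \frac{b}{a - 3\xi} + a \ln \frac{a}{b + 3\xi}
\le \Delta \Lambda + b \ln \frac{1}{1 - 3\xi/a}
\le \Delta \Lambda + \frac{6\xi}{a} .
\]

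Let $X'$ be the set of all words in~$Y$ that satisfy the inequality in~(M2). We
have shown that
\[
\Exp |X'| \ge \tfrac{1}{2} \, e^{-\sqrt{n}} \, |X| \cdot e^{-It - o(n)} ,
\]
so~(M3) holds for some outcome of the draws.
\end{proof}

The point of~(M3) is its main term. When the radius of a ball is close
to~$\rho n$ and is reduced by~$\Delta t$, the logarithm of its volume drops by
about $\Delta \Lambda t$. Thus, to first order, the move preserves the density
of the words within the ball.

\begin{proof}[Proof of Theorem~\ref{thm:ordinary}]
Let $\xi > 0$ be sufficiently small in terms of~$q$ and~$\rho$, and set
\[
g = \left\lfloor \frac{\ln (1/\xi)}{\ln (2/a)} \right\rfloor , \qquad
N = \left\lfloor \frac{\ln (1/\xi)}{2 \ln (3/\rho)} \right\rfloor , \qquad
s_k = \xi^3 \cdot (\rho/3)^k .
\]
Note that $s_k \ge \xi^{7/2}$ for $0 \le k \le N$. We prove that
\begin{equation}
\label{eq:claim}
g N > L \quad \Longrightarrow \quad
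R_q(\rho,L) \le 1 - \Ent(\rho) - \frac{\xi^4}{\ln q} .
\end{equation}
The theorem follows by taking $\xi = 2^{-\kappa' \sqrt{L}}$ with a sufficiently
large constant $\kappa' = \kappa'(q,\rho)$.

Suppose that~(\ref{eq:claim}) fails. Then $gN > L$, and there are arbitrarily
long $(\rho n,L)$-list decodable codes~$\code$ with
\[
\ln |\code| \ge \bigl( \ln q - h(\rho) - \xi^4 \bigr) n .
\]
We keep~$\xi$ and~$L$ fixed and let~$n$ be large. For $k = 0, 1, \ldots, N$ we
construct a center $\by_k \in F^n$ and a set $X_k \subseteq \code$ such that
\begin{equation}
\label{eq:inv1}
\dist(\bx,\by_k) \le (\rho + \Delta s_k) n + k
\quad \textrm{for every } \bx \in X_k
\end{equation}
and
\begin{equation}
\label{eq:inv2}
\ln |X_k| \ge
\Bigl( \Delta \Lambda s_k - 2\xi^4 - \frac{6\xi}{a} (s_0 - s_k) \Bigr) n - o(n) .
\end{equation}
The coefficient of~$n$ in~(\ref{eq:inv2}) is at least
$\Delta \Lambda \xi^{7/2} - (2 + 6/a) \xi^4$, which is positive for small~$\xi$.
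Hence, each $X_k$ will be exponentially large in~$n$.

For $k = 0$ we average over all centers. By~(\ref{eq:sphere}), some ball of
radius $(\rho + \Delta s_0) n$ contains a set $X_0$ of codewords with
\[
\ln |X_0| \ge \bigl( h(\rho + \Delta s_0) - h(\rho) - \xi^4 \bigr) n - o(n) .
\]
Let $\by_0$ be its center. Since
$h(\rho + \Delta s_0) - h(\rho) = \Delta \Lambda s_0 - O(\xi^6)$, we
obtain~(\ref{eq:inv2}).

Now let $k \in [N]$. Delete from $X_{k-1}$ the codewords that were selected in
earlier rounds, as well as those within distance $\rho n$ of $\by_{k-1}$. At
most $gN + L$ words are deleted. Apply Lemma~\ref{lem:move} to the remaining
set, with $\by = \by_{k-1}$ and $\mu = s_{k-1} - s_k$. This selects~$g$ new
codewords, and we let $\by_k = \by'$ and $X_k = X'$. Then~(M2)
gives~(\ref{eq:inv1}), and~(M3) gives~(\ref{eq:inv2}).

Finally, let~$\bx$ be a codeword that was selected in round~$k$. The later moves
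have total length at most $s_k n$. Hence, by~(M1) and~(\ref{eq:inv1}),
\begin{align*}
\dist(\bx,\by_N)
& \le \dist(\bx,\by_{k-1}) - \lfloor (s_{k-1} - s_k) n \rfloor + s_k n \\
& \le \bigl( \rho - (1 - \Delta) s_{k-1} + 2 s_k \bigr) n + k \\
& \le (\rho - s_k) n + k ,
\end{align*}
where the last step uses $(1-\Delta) s_{k-1} \ge \rho s_{k-1} = 3 s_k$. For
large~$n$, the ball of radius $\rho n$ around $\by_N$ thus contains all the
$gN > L$ selected codewords, a contradiction.
\end{proof}

\section{Strongly list decodable codes}
\label{sec:strong}

The distance distribution of a code $\code \subseteq F^n$ is given by
\[
A_w = \frac{1}{|\code|} \,
\bigl| \{ (\bx,\bx') \in \code \times \code : \dist(\bx,\bx') = w \} \bigr| ,
\qquad 0 \le w \le n .
\]
We show in Section~\ref{sec:distance} that strong list decodability makes $A_w$
small over a range of distances, and in Section~\ref{sec:moments} that a code
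with this property must itself be small. The two facts are combined in
Section~\ref{sec:spheres}.

\subsection{The distance distribution}
\label{sec:distance}

As in~\cite{GN}, the lists that we consider consist of one codeword that is
close to the center and~$L$ codewords that are slightly beyond the decoding
radius.

\begin{lemma}
\label{lem:distance}
Let $\code \subseteq F^n$ be strongly-$(\rho n,L)$-list decodable. Let
$\sigma \in (0,\theta)$ and let~$t$ be an integer with $0 < t < \theta n$, such
that
\begin{equation}
\label{eq:budget}
\sigma n + n^{2/3} + L t \le (L+1) \rho n .
\end{equation}
Then, for every nonnegative integer $w \le (\sigma * (t/n)) \, n$,
\[
A_w \le L + 2 (n+1)^2 L \, q^{-n \Ent(t/n)} \cdot S_w .
\]
\end{lemma}

\begin{proof}
We bound the number $N_w$ of codewords at distance~$w$ from any given codeword,
which we may take to be~$\bm{0}$ by translating the code. Let~$B$ be the ball of
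radius $\sigma n + n^{2/3}$ around~$\bm{0}$. By~(\ref{eq:budget}),
\begin{equation}\label{eq:few}
\textrm{every } \by \in B \textrm{ is within distance } t
\textrm{ of fewer than } L \textrm{ nonzero codewords} ;
\end{equation}
otherwise, $L$ such codewords together with~$\bm{0}$ would violate strong list
decodability. Taking $\by = \bm{0}$, we get $N_w \le L$ for $w \le t$.

Assume now that $w > t$, and choose $\sigma' \in (0,\sigma]$ with
$\sigma' * (t/n) = w/n$. Let $Y$ and $E$ be independent random words with
distributions $\Noise_{\sigma'}^{\,n}$ and $\Noise_{t/n}^{\,n}$, respectively.
Then $X = Y + E$ has distribution $\Noise_{w/n}^{\,n}$.

Fix a word~$\bx$ of weight~$w$ and condition on $X = \bx$. The pairs
$(Y_i,E_i)$, $i \in [n]$, remain independent. By the symmetry among the nonzero
symbols, the conditional probabilities of the events $Y_i \ne 0$ and
$Y_i \ne X_i$ depend only on whether $x_i = 0$. Moreover, the fraction of
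nonzero entries in~$\bx$ equals $\Prob \{ X_i \ne 0 \}$. Therefore, the
conditional means of $\wt(Y)$ and $\wt(E)$ equal their unconditional means,
$\sigma' n$ and~$t$. Lemma~\ref{lem:bits} now yields
\[
\Prob \{ Y \in B, \; \wt(E) = t \mid X = \bx \}
\ge \frac{1}{n+1} - e^{-2 n^{1/3}} \ge \frac{1}{2(n+1)} .
\]
We have $\Prob \{ X = \bx \} = q^{-n \Ent(w/n)}$, and each value of~$E$ of
weight~$t$ has probability $q^{-n \Ent(t/n)}$. Hence,
\[
\Prob \{ Y \in B, \; \dist(Y,\bx) = t \} \cdot q^{-n \Ent(t/n)}
= \Prob \{ Y \in B, \; \wt(E) = t, \; X = \bx \}
\ge \frac{q^{-n \Ent(w/n)}}{2(n+1)} .
\]
Sum this over the $N_w$ codewords~$\bx$ of weight~$w$. By~(\ref{eq:few}), the
probabilities on the left add up to at most~$L$, so
\[
N_w \le 2(n+1) L \, q^{\,n \Ent(w/n) - n \Ent(t/n)} .
\]
The result follows from~(\ref{eq:sphere}).
\end{proof}

\subsection{A moment inequality}
\label{sec:moments}

When~$L$ is large and $t > \rho n$, Lemma~\ref{lem:distance} reaches relative
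distances only up to about $\rho * \rho$. This is the Elias--Bassalygo bound on
the minimum distance at rate $1 - \Ent(\rho)$, so we need a method that improves
on that bound. We use the power moments of Sidelnikov~\cite{Sidelnikov} and
Welch~\cite{Welch}. Related lower bounds on distance distributions were derived
by linear programming in~\cite{ABL01}, \cite{KL}, and~\cite{Litsyn}.

A set $\KK \subseteq F^n$ with $|\KK| \ge 2$ is \emph{distance invariant} if the
fraction $\pi_w$ of its words that lie at distance~$w$ from $\be \in \KK$ does
not depend on~$\be$. For such a set and a positive integer~$m$, define the
positive numbers
\begin{equation}
\label{eq:Dzeta}
D = \sum_w \pi_w \, w
\qquad \textrm{and} \qquad
\zeta = \Bigl( \sum_w \pi_w (D - w)^{2m} \Bigr)^{1/(2m)} .
\end{equation}

\begin{lemma}
\label{lem:moments}
Let $\KK$, $m$, $D$, and~$\zeta$ be as above, and let $\alpha, \beta \ge 0$.
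Suppose that a code $\code \subseteq F^n$ satisfies
$A_w \le \alpha + \beta S_w$ for every integer $0 \le w < D - \zeta/2$. Then
\[
|\code| \le 3 q^n \left( \beta \cdot \frac{n}{\zeta}
+ \frac{\alpha n}{|\KK|} \Bigl( \frac{n}{\zeta} \Bigr)^{2m+1} \right) .
\]
\end{lemma}

\begin{proof}
If all rows of a positive semidefinite matrix have the same average, then
subtracting this average from every entry leaves the matrix positive
semidefinite: only the eigenvalue of the all-one vector changes, and it becomes
zero.

The matrix $(n - \dist(\be,\be'))_{\be,\be' \in \KK}$ is the Gram matrix of the
indicator vectors of the sets $\{ (i,e_i) : i \in [n] \}$, and its rows have
average $n - D$. Hence, $(D - \dist(\be,\be'))_{\be,\be' \in \KK}$ is positive
semidefinite. By the Schur product theorem, so are its entrywise powers, and the
rows of the $(2m)$th power have average $\zeta^{2m}$. Thus, for every
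$T \subseteq \KK$,
\begin{equation}
\label{eq:psd}
\sum_{\be,\be' \in T} (D - \dist(\be,\be'))^{2m+1} \ge 0
\qquad \textrm{and} \qquad
\sum_{\be,\be' \in T} (D - \dist(\be,\be'))^{2m} \ge |T|^2 \zeta^{2m} .
\end{equation}

Take $T = \varphi(\code) \cap \KK$, where~$\varphi$ is a uniformly random
isometry of $F^n$. Isometries act transitively on the $q^n S_w$ ordered pairs of
words at distance~$w$, and $|\KK|^2 \pi_w$ of these pairs lie in~$\KK$. The
expected number of ordered pairs in~$T$ at distance~$w$ is therefore
\[
M_w = |\code| A_w \cdot \frac{|\KK|^2 \pi_w}{q^n S_w} .
\]
In addition, $\sum_w M_w = \Exp |T|^2 \ge (\Exp |T|)^2
= (|\code| |\KK|/q^n)^2$. Let~$W$ be a random variable that takes the value~$w$
with probability proportional to $M_w$. For $w < D - \zeta/2$ we then have
\begin{equation}
\label{eq:ProbW}
\Prob \{ W = w \} \le \frac{q^n}{|\code|} \cdot \frac{A_w \pi_w}{S_w}
\le \frac{q^n}{|\code|} \Bigl( \beta \pi_w + \frac{\alpha}{|\KK|} \Bigr) ,
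\end{equation}
where we used $\pi_w \le S_w/|\KK|$.

Write $Z = D - W$. Taking expectations in~(\ref{eq:psd}) gives
$\Exp Z^{2m+1} \ge 0$ and $\Exp Z^{2m} \ge \zeta^{2m}$. Consequently, by
Jensen's inequality,
\[
\Exp \bigl( \max \{ Z,0 \} \bigr)^{2m+1} \ge \tfrac{1}{2} \, \Exp |Z|^{2m+1}
\ge \tfrac{1}{2} \, \zeta^{2m+1} .
\]
The values $Z \le \zeta/2$ contribute at most $\zeta^{2m+1}/8$ to the left-hand
side. The other values correspond to at most~$n$ integers~$w$, each with
$0 < D - w \le n$. Thus,
\[
\frac{3}{8} \, \zeta^{2m+1}
\le \sum_{w < D - \zeta/2} \Prob \{ W = w \} \, (D - w)^{2m+1}
\stackrel{\textrm{(\ref{eq:ProbW})}}{\le}
\frac{q^n}{|\code|} \Bigl( \beta \, n \, \zeta^{2m}
+ \frac{\alpha \, n^{2m+2}}{|\KK|} \Bigr) ,
\]
which implies the lemma.
\end{proof}

\subsection{Applying the inequality to spheres}
\label{sec:spheres}

For Theorem~\ref{thm:strong} we take~$\KK$ to be a sphere. The next lemma,
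proved in the Appendix, says that a moment of order about $\lambda^2 n$ already
makes~$\zeta$ of order $\lambda n$.

\begin{lemma}
\label{lem:spheres}
Fix $\rho \in (0,\theta)$ and $\lambda \in (0,1)$, and let~$n$ be sufficiently
large. Let~$\KK$ be the set of all words of weight $r = pn$ in $F^n$, where
$p \in [\rho,\theta)$, and let $m = \lceil q \lambda^2 n \rceil$. Then~$\KK$ is
distance invariant, and the quantities in~(\ref{eq:Dzeta}) satisfy
\[
D = (p * p) \, n \qquad \textrm{and} \qquad \zeta \ge \lambda \rho n/4 .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
Choose $\lambda \in (0,1)$ so small that $\gamma = \lambda \rho/32$ satisfies
$\rho + \gamma < \theta$ and
\begin{equation}
\label{eq:lambda}
2 q \lambda^2 \log_q \frac{4}{\lambda \rho}
\le \Ent(\rho + \gamma) - \Ent(\rho + \gamma/2) .
\end{equation}
This is possible because, as $\lambda \to 0$, the left-hand side is
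$o(\lambda)$, whereas the right-hand side is asymptotic to
$\Ent'(\rho) \lambda \rho/64$, with $\Ent'(\rho) > 0$. Below, the hidden
constants and the threshold on~$n$ depend only on~$q$ and~$\rho$.

Let~$\KK$ and~$m$ be as in Lemma~\ref{lem:spheres}, with
$r = \lfloor (\rho + \gamma) n \rfloor$. Then
$D \le (\rho * \rho + 2\gamma) n$ and $\zeta/2 \ge 4 \gamma n$, so
\[
D - \zeta/2 \le (\rho * \rho - 2\gamma) n .
\]
Next, let
\[
\sigma = \rho - \gamma \qquad \textrm{and} \qquad
t = \Bigl\lfloor \Bigl( \rho + \frac{\gamma}{2L} \Bigr) n \Bigr\rfloor .
\]
Condition~(\ref{eq:budget}) holds once $n^{2/3} \le \gamma n/2$, and for
large~$n$ we have
\[
\sigma * (t/n) \ge \rho * \rho - \gamma - 1/n \ge \rho * \rho - 2\gamma .
\]
By Lemma~\ref{lem:distance}, the hypothesis of Lemma~\ref{lem:moments} therefore
holds with
\[
\alpha = L \qquad \textrm{and} \qquad
\beta = 2 (n+1)^2 L \, q^{-n \Ent(t/n)}
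= O(n^2) \cdot L \, q^{-n \Ent(\rho + \gamma/(2L))} .
\]

We have $n/\zeta \le 4/(\lambda \rho)$ and $2m + 1 \le 2 q \lambda^2 n + 3$.
Hence, by~(\ref{eq:sphere}),
\[
\frac{n}{|\KK|} \Bigl( \frac{n}{\zeta} \Bigr)^{2m+1}
\le O(n^2) \cdot q^{-n \Ent(\rho + \gamma)}
\Bigl( \frac{4}{\lambda \rho} \Bigr)^{2 q \lambda^2 n}
\stackrel{\textrm{(\ref{eq:lambda})}}{\le}
O(n^2) \cdot q^{-n \Ent(\rho + \gamma/2)} .
\]
Since $\Ent$ is increasing on $[0,\theta]$, Lemma~\ref{lem:moments} yields
\[
|\code| \le O(n^2) \cdot L \, q^{\,n \left( 1 - \Ent(\rho + \gamma/(2L)) \right)} .
\]
By concavity, $\Ent(\rho + \gamma/(2L)) \ge \Ent(\rho) + c/L$, where
$c = \Ent(\rho + \gamma/2) - \Ent(\rho) > 0$. The $O(n^2)$ factor is at most
$n^3$ for large~$n$, which completes the proof.
\end{proof}

\section{The large-alphabet case}
\label{sec:large}

Over large alphabets it is better to take for~$\KK$ the set that underlies the
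Singleton bound, namely, all words that vanish on a given set of coordinates.

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Since $\delta/\theta < \Ent(\delta) < 1$, the number $\sigma_q(\delta)$ lies in
$(0,\theta)$, and by its definition,
\[
\sigma_q(\delta) * \delta = \theta \, \Ent(\delta) .
\]
Suppose that~(\ref{eq:explicit}) fails, and choose
$\sigma \in (\sigma_q(\delta),\theta)$ such that
$\sigma + L \delta < (L+1) \rho$. Let $\code \subseteq F^n$ be
strongly-$(\rho n,L)$-list decodable, where~$n$ is large, and set
$t = \lfloor \delta n \rfloor$. Then~(\ref{eq:budget}) holds.

Let $u = \lceil \Ent(\delta) n \rceil$, and take
$\KK = F^u \times \{0\}^{n-u}$ and $m = 1$. This set is distance invariant and
$(\pi_w)$ is binomial, so $D = \theta u$ and
$\zeta^2 = u \theta (1-\theta) \ge 1$. Since
$\sigma * \delta > \theta \, \Ent(\delta)$, we also have
$D \le (\sigma * (t/n)) \, n$. Lemmas~\ref{lem:distance} and~\ref{lem:moments}
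now give
\[
|\code| \le 3 L \, q^n
\bigl( 2 n (n+1)^2 q^{-n \Ent(t/n)} + n^4 q^{-u} \bigr)
= q^{\,n (1 - \Ent(\delta)) + o(n)} .
\]
Hence, $R^*_q(\rho,L) \le 1 - \Ent(\delta)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:large}]
For every $x \in [0,1]$ we have $\Ent(x) \le x + 1/\log_2 q$, so the lower bound
on $R^*_q(\rho,L)$ follows from~(\ref{eq:random}).

For the upper bound, let $\eta = 5/((1-\rho) \log_2 q)$, and assume that~$q$ is
so large that $\eta < \rho$ and $1/q \le (1-\rho)/4$. Set
$\delta = \rho + (\rho - \eta)/L$. The assumption on~$L$ gives
$\delta \le (1+\rho)/2$, and hence $\theta - \delta \ge (1-\rho)/4$. Therefore,
\[
\sigma_q(\delta) \le \frac{\Ent(\delta) - \delta}{\theta - \delta} < \eta ,
\]
which means that~(\ref{eq:explicit}) fails. By Theorem~\ref{thm:explicit} and
concavity,
\[
R^*_q(\rho,L) \le 1 - \Ent(\delta)
\le 1 - \Ent(\rho) - \Ent'(\delta) \cdot \frac{\rho - \eta}{L} .
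\]
It remains to note that
$\Ent'(\delta) \ge \log_q \bigl( (q-1)(1-\rho)/2 \bigr) = 1 - O(1/\log q)$.
\end{proof}

\appendices

\section{Skipped proofs}
\label{sec:skipped}

\begin{proof}[Proof of Inequality~(\ref{eq:random})]
Let $M = q^{\,n (1 - \Ent(\rho) - \Ent(\rho)/L)}$, and retain each word of $F^n$
independently with probability $M/q^n$. Call a set of $L+1$ words bad if their
distances to some word sum to at most $(L+1) \rho n$. An ordered bad set is
specified by that word and by a vector in $F^{(L+1)n}$ of weight at most
$(L+1) \rho n$, and there are at most $q^{(L+1) n \Ent(\rho)}$ such vectors.
Hence, the expected number of retained bad sets is at most
\[
\frac{q^{\,n + (L+1) n \Ent(\rho)}}{(L+1)!} \Bigl( \frac{M}{q^n} \Bigr)^{L+1}
= \frac{M}{(L+1)!} \le \frac{M}{2} .
\]
Deleting one word from each of them leaves at least $M/2$ words on average.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:regular}]
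Regard $P_Y = (P_{Y,i}(z))_{i \in [n], z \in F}$ as a real vector; its Euclidean
norm satisfies $\| P_Y \|^2 \le n$. Choose a nonempty $Y \subseteq X$ that
maximizes
\[
\Phi(Y) = \| P_Y \|^2 + \sqrt{n} \, \ln |Y| .
\]
From $\Phi(Y) \ge \Phi(X)$ we get $|Y| \ge e^{-\sqrt{n}} |X|$.

Fix~$J$ and~$\bv$. The sum $\sum_{i \in J} P_{Y,i}(v_i)$ is the average, over
$\bx \in Y$, of the count $| \{ i \in J : x_i = v_i \} |$. Let $Y_1$ consist of
the words in~$Y$ whose count exceeds this average by more than $n^{7/8}$.
Suppose that $f = |Y_1|/|Y|$ is positive, and let $Y_2 = Y \setminus Y_1$, which
is necessarily nonempty. By the Cauchy--Schwarz inequality,
$\| P_{Y_1} - P_Y \|^2 \ge n^{7/4}/n = n^{3/4}$. Since
$P_Y = f P_{Y_1} + (1-f) P_{Y_2}$, it follows that
\[
f \| P_{Y_1} \|^2 + (1-f) \| P_{Y_2} \|^2 \ge \| P_Y \|^2 + f n^{3/4} .
\]
Also, $f \ln |Y_1| + (1-f) \ln |Y_2| \ge \ln |Y| - \ln 2$. The maximality
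of~$Y$ now gives
\[
0 \ge f \Phi(Y_1) + (1-f) \Phi(Y_2) - \Phi(Y) \ge f n^{3/4} - \sqrt{n} \, \ln 2 ,
\]
so $f \le n^{-1/4}$. The same argument applies to the words whose count is more
than $n^{7/8}$ below the average.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:spheres}]
The isometries that fix~$\bm{0}$ act transitively on~$\KK$, so~$\KK$ is distance
invariant. Each entry of a uniformly random word in~$\KK$ has distribution
$\Noise_p$, whence $D = (p * p) \, n \ge \rho n$. Fixing $\be \in \KK$, we also
have $D = \sum_{i \in [n]} (1 - \Noise_p(e_i))$.

Let $P = \Noise_p^{\,n}$, and let~$Q$ be the product distribution whose $i$th
entry is copied from $e_i$ with probability~$\lambda$ and is drawn from
$\Noise_p$ otherwise. Under~$Q$, the mean weight is~$r$ and the mean distance
from~$\be$ is $(1-\lambda) D$. By Lemma~\ref{lem:bits}, the set
\[
\mathcal{E} = \bigl\{ \bx \in \KK : \dist(\bx,\be) \le (1 - \lambda/2) D \bigr\}
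\]
satisfies, for large~$n$,
\[
Q(\mathcal{E}) \ge \frac{1}{n+1} - e^{-\lambda^2 \rho^2 n/2} \ge \frac{1}{2(n+1)} .
\]
Next, since $\sum_{i \in [n]} 1/\Noise_p(e_i) = (n-r)/(1-p) + r(q-1)/p = qn$,
\[
\sum_{\bx \in F^n} \frac{Q(\bx)^2}{P(\bx)}
= \prod_{i \in [n]}
\Bigl( 1 + \lambda^2 \Bigl( \frac{1}{\Noise_p(e_i)} - 1 \Bigr) \Bigr)
\le e^{(q-1) \lambda^2 n} .
\]
As~$P$ is constant on~$\KK$, the Cauchy--Schwarz inequality gives, for
large~$n$,
\[
\frac{|\mathcal{E}|}{|\KK|} \ge P(\mathcal{E})
\ge Q(\mathcal{E})^2 \, e^{-(q-1) \lambda^2 n} \ge e^{-m} .
\]
Hence, $\zeta^{2m} \ge e^{-m} (\lambda D/2)^{2m}$, that is,
$\zeta \ge \lambda D/(2\sqrt{e}) \ge \lambda \rho n/4$.
\end{proof}

\end{document}
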